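# Polynomial hulls and the minimal control time of subelliptic heat equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a geometric control condition for the heat equation of the sub-Laplacian on CR spheres, Heisenberg nilmanifolds and unit tangent bundles of hyperbolic surfaces. The control set is an arbitrary open set. Up to the usual distinction between a set and its closure, the condition is necessary and sufficient and gives the exact minimal time. On the sphere, this time is determined by the largest centred ball in the polynomial hull of the cone over the control set. The method also gives the minimal time of the Grushin equation for disconnected control sets and sets with caves, which Duprez and Koenig left open.

## 1. Introduction

Let $\mathcal L\ge0$ be a sub-Laplacian on a compact manifold $M$, and let $\omega\subset M$ be nonempty and open. Null-controllability of the heat equation from $\omega$ in time $T$ is equivalent to the observability inequality
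$$\|e^{-T\mathcal L}u\|_{L^2(M)}\le C\|e^{-t\mathcal L}u\|_{L^2((0,T)\times\omega)},\qquad u\in L^2(M).\tag{1.1}$$
Let $T^*(\omega)\in[0,\infty]$ be the infimum of the times for which it holds. For elliptic operators $T^*(\omega)=0$ [LR]. For operators of step two it can be positive or infinite. We ask which sets control the equation, and in what time.

### Previous results

**Contact structures.** Beauchard and Cannarsa [BC] proved that the Heisenberg heat equation on $(-1,1)\times\mathbb T^2$ has a positive finite minimal time for slices and tubes. Beauchard, Dardé and Ervedoza [BDE] computed it for observation from one boundary face. All these sets are invariant under the centre of the group. For arbitrary open sets, Laurent and Léautaud [LL] proved quantitative *approximate* controllability. To my knowledge, no criterion for null-controllability from general open sets was known on any contact manifold.

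**Grushin operators.** Strips are treated in [BCG, BMM, BDE], spherical crowns in [T], and invariant sets in higher dimension in [DT, HWY]. Koenig [K] showed that a set missing a horizontal strip never controls the planar equation.

The upper bounds of Duprez–Koenig [DK] and Dardé–Koenig–Royer [DKR] require $\omega$ to contain a path crossing the domain. Disconnected sets, caves and pinched sets are listed as open problems in [DK, §4].

Boulard, Hayat and Trélat [BHT] recently treated non-separated analytic coefficients, assuming that full annuli on both sides of a thin collar are observed. They obtain the exact time for the exterior of a collar bounded by two graphs. For other sets their upper and lower bounds can differ.

### The models

Each manifold below has a natural volume and a circle action with generator $\partial_\theta$. Put $D=-i\partial_\theta$.

1. **CR spheres.** Here $M=S^{2n+1}\subset\mathbb C^{n+1}$, $n\ge1$, with action $z\mapsto e^{i\theta}z$ and $\mathcal L=\frac12(-\Delta_M-D^2)$. The fields $W_\alpha$ are $z_i\partial_{\bar z_l}-z_l\partial_{\bar z_i}$, $i<l$. Set $\kappa=1$.
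2. **Heisenberg nilmanifolds.** Here $M=\Gamma\backslash\mathbb H^n$, where $\Gamma$ is a cocompact lattice with centre $2\pi\mathbb Z$. Put $X_\alpha=\partial_{x_\alpha}$, $Y_\alpha=\partial_{y_\alpha}+x_\alpha\partial_\theta$, $\mathcal L=-\sum(X_\alpha^2+Y_\alpha^2)$ and $W_\alpha=(X_\alpha-iY_\alpha)/\sqrt2$. Set $\kappa=0$.
3. **Unit tangent bundles** of closed oriented hyperbolic surfaces, with the rotation of the fibres, $n=1$ and $\kappa=-\frac12$.
4. **The Grushin sphere** $S^2$, with rotation about the polar axis, $n=1$ and $\kappa=\frac12$.

In models 3 and 4, $\mathcal L=-X^2-Y^2$ and $W=(X-iY)/\sqrt2$. Here $X,Y$ are the standard horizontal fields, respectively the other two rotation fields, with signs chosen so that
$$[X,Y]=\partial_\theta,\qquad[\partial_\theta,X]=2\kappa Y,\qquad[\partial_\theta,Y]=-2\kappa X.$$

Let $\mathcal A$ be the algebra spanned by the smooth eigenfunctions of $D$ that are annihilated by all the $W_\alpha$. For compact $E\subset M$ define
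$$\Theta(E)=\inf\Big\{S>0:\ \sup_M|e^{-SD}g|\le\sup_{s\ge0}\sup_E|e^{-sD}g|\ \text{ for all }g\in\mathcal A\Big\},\tag{1.2}$$
with $\inf\emptyset=\infty$. If the inequality holds for $S$, it holds for $S'>S$: apply it to $e^{-(S'-S)D}g$.

On $S^{2n+1}$, the algebra $\mathcal A$ consists of the holomorphic polynomials, and $e^{-sD}g(z)=g(e^{-s}z)$. Thus $e^{-\Theta(E)}$ is the radius of the largest ball centred at $0$ in the polynomial hull of the cone $\{rz:0\le r\le1,\ z\in E\}$.

### New results

**Theorem 1.** *In each of the four models, every nonempty open set $\omega$ satisfies*
$$\frac1n\,\Theta(\overline\omega)\ \le\ T^*(\omega)\ \le\ \frac1n\inf_{E\subset\omega\ \mathrm{compact}}\Theta(E).$$
*For any continuous $\varphi:M\to\mathbb R$, the two bounds coincide for $\omega=\{\varphi<c\}$, for all but countably many $c>\min\varphi$.*

**Corollary 2.**

*(a) On $S^{2n+1}$, the cap $\{\operatorname{Re}z_1<c\}$ has $T^*=\frac1n\log\frac1c$ if $0<c<1$, and $T^*=\infty$ if $-1<c\le0$. So a cap controls the equation exactly when it is larger than a hemisphere.*

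*(b) In models 1–3 with $n=1$, let $\pi:M\to\Sigma=M/S^1$. Give $\Sigma$ the metric for which $\mathcal L$ induces $-\Delta$. Let $\Omega\subset\Sigma$ be a nonempty, smoothly bounded open set with $\overline\Omega\ne\Sigma$. Then*
$$T^*(\pi^{-1}\Omega)=\max\tau,\qquad\text{where }-\Delta\tau=1\text{ in }\Sigma\setminus\overline\Omega,\quad\tau=0\text{ on }\overline\Omega.$$

Next let $B_R\subset\mathbb R^n$ be the ball of radius $R$ about $0$, with $n\ge1$, and let $\mathbb T=\mathbb R/2\pi\mathbb Z$. Consider the Dirichlet Grushin operator $\mathcal L=-\Delta_x-|x|^2\partial_y^2$ on $B_R\times\mathbb T$. Put
$$d(E)=\sup_y\ \inf\{|x|:(x,y)\in E\}.$$

**Theorem 3.** *Every nonempty open set $\omega\subset B_R\times\mathbb T$ satisfies*
$$\frac{\min(d(\overline\omega),R)^2}{2n}\le T^*(\omega)\le\frac{d(\omega)^2}{2n}.$$
*The upper bound also holds on $B_R\times(0,\pi)$ with Dirichlet conditions, for $\omega$ relatively open in $B_R\times[0,\pi]$, with the supremum taken over $y\in[0,\pi]$.*

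For $n=1$ the lower bound is due to [DK], who also prove it on the rectangle. The new upper bound shows that it is sharp whenever $d(\omega)=d(\overline\omega)<\infty$, with no connectedness assumption. This covers disconnected sets and caves. For example, if two open arcs $I,I'$ cover $\mathbb T$ and $0<r<r'<R$, then $((r,r')\times I)\cup((-r',-r)\times I')$ has $T^*=r^2/2$.

We do not decide observability at $T=T^*$. Nor do we treat the exceptional sets, such as pinched ones, for which our two bounds differ, or the Dirichlet slab of [BC].

### Method

The key idea comes from Dardé and Trabut [DT], who build on Miller [M]. They run a Lebeau–Robbiano iteration along infinite-dimensional invariant subspaces indexed by a second quantum number, the degree of spherical harmonics. This localises the observation without changing the critical time.

We take the Landau level as the second quantum number. Since $\omega$ is not invariant, the observation does not decompose into Fourier modes. Instead we separate the first $N$ levels *inside* $\omega$, using polynomials in $\mathcal L$ and $D$, and then reduce each level to $\mathcal A$. This costs $e^{CN^3\log N}$, whereas the remaining modes decay like $e^{-tN^4}$.

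The lower bounds follow Koenig's use of holomorphic solutions [K, DK]. A splitting into slow and fast transverse modes also appears in [BHT, HWY], where the observation contains an invariant set.

## 2. An abstract observability theorem

Let $M$ be a compact connected manifold, possibly with boundary, with a smooth positive measure and a measure-preserving circle action. Let $\mathcal L=\sum V_i^*V_i$, where the $V_i$ are smooth real vector fields. Assume that $\mathcal L$ commutes with the action and that $\mathcal L+D^2$ is elliptic. We impose Dirichlet conditions and take $\omega$ in the interior of $M$.

There is an orthonormal basis of smooth joint eigenfunctions of $(\mathcal L,D)$. We write $(\lambda,k)$ for their eigenvalues and call $k\in\mathbb Z$ the frequency. Complex conjugation changes $(\lambda,k)$ into $(\lambda,-k)$. We assume
$$\lambda\ge n|k|\tag{2.1}$$
for some $n\ge1$. By density, it suffices to prove (1.1) on the space $\mathcal E$ of finite sums of joint eigenfunctions. For $v\in\mathcal E$ write
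$$v(t)=e^{-t\mathcal L}v,\qquad\|v\|=\|v\|_{L^2(M)},\qquad\|v\|_a=\|e^{-a|D|}v\|.$$

We use the elliptic spectral inequality for $\mathcal L+D^2$ ([JL]; see [BM] for general densities). For every nonempty open $\omega_0$ there is $C$ such that
$$\|v\|\le Ce^{C\mu}\|v\|_{L^2(\omega_0)}\tag{2.2}$$
whenever all the modes of $v$ satisfy $\lambda+k^2\le\mu^2$.

Fix $\kappa\in\mathbb R$ and $0<a<b$. Put
$$\Lambda_j(k)=(n+2j)k+2\kappa j(j+n).$$
For $k>0$, let $H_{j,k}$ be the span of the joint eigenfunctions of frequency $k$ with $|\lambda-\Lambda_j(k)|\le e^{-bk}$. Put $H_{j,-k}=\overline{H_{j,k}}$.

Throughout, $N$ is a large integer and **$K=N^3$**. Constants $C,c>0$ do not depend on $N$, $j$ or $k$.

**Theorem 4.** *Suppose there is a compact set $G\subset(0,b)\times\omega$ such that the following hold for all large $N$.*

- **(H1)** *Every joint eigenfunction with $k>K$ and $\lambda\le Nk$ lies in $H_{j,k}$ for some $0\le j<N$.*
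- **(H2)** *For $0\le j<N$ and every finite sum $f\in\sum_{k>K}H_{j,k}$,*
$$\|f\|_a\le e^{N^2}\|e^{-sD}f\|_{L^2(G)},$$
*where $s$ is the first coordinate on $G$.*

*Then (1.1) holds for every $T>b/n$.*

Set $T_0=b/n$, $U=(0,T_0)\times\omega$ and $\operatorname{Obs}(v)=\|v(\cdot)\|_{L^2(U)}$. Fix a product metric on $\mathbb R\times M$, and let $U_r$ be the set of points at distance greater than $r$ from the complement of $U$.

### 2.1. Differentiating the observation

**Lemma 5.** *Let $Q$ be a product of at most $3K$ factors $c_1\mathcal L+c_2D+c_3$ with $|c_i|\le K$. Then, for $v\in\mathcal E$,*
$$\|Qv(\cdot)\|_{L^2(U_{1/K})}\le K^{CK}\operatorname{Obs}(v).$$

*Proof.* Let $r\ge0$ and $0<h\le1$. Choose a real $\chi\in C_c^\infty(U_r)$ equal to $1$ on $U_{r+h}$, whose derivatives of order $i\le2$ are bounded by $Ch^{-i}$. Multiplying the heat equation by $\chi^2\bar v$ and integrating gives
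$$\sum_i\|\chi V_iv\|_{L^2}^2\le Ch^{-2}\|v\|_{L^2(U_r)}^2.$$
The function $w=\chi^2v$ satisfies
$$(\partial_t+\mathcal L)w=v\,(\partial_t+\mathcal L)(\chi^2)-4\sum_i(V_i\chi)\,\chi V_iv.$$
The right side has $L^2$ norm at most $Ch^{-2}\|v\|_{L^2(U_r)}$.

Since $w$ has compact support, $\|(\partial_t+\mathcal L)w\|_{L^2}^2=\|\partial_tw\|_{L^2}^2+\|\mathcal Lw\|_{L^2}^2$. By (2.1), $\|Dw\|_{L^2}\le\|\mathcal Lw\|_{L^2}$. Hence
$$\|\mathcal Lv\|_{L^2(U_{r+h})}+\|Dv\|_{L^2(U_{r+h})}\le Ch^{-2}\|v\|_{L^2(U_r)}.$$
Both $\mathcal L$ and $D$ map solutions to solutions. Iterate with $h=1/(3K^2)$. ∎

### 2.2. Finitely many levels

Let $\mathcal F_N\subset\mathcal E$ be spanned by the joint eigenfunctions with $\lambda\le N\max(|k|,K)$.

**Proposition 6.** *For large $N$ and all $v\in\mathcal F_N$, we have $\|v\|_a\le K^{CK}\operatorname{Obs}(v)$.*

*Proof.* Put $\eta=(b-a)/4$. Write $v=v_0+v_1$, where $v_0$ contains the frequencies $|k|\le K$. By (H1), $v_1$ is a sum of mutually orthogonal components, one in each *level*
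$$(j,\pm):\quad\sum_{\pm k>K}H_{j,k},\qquad 0\le j<N.$$

Consider the $2N$ operators $\ell_j^\pm=\mathcal L-\Lambda_j(\pm D)$, $j<N$. They act as scalars on a joint eigenfunction in the level $(j,\pm)$. The scalar of $\ell_j^\pm$ has modulus at most $e^{-b|k|}$. Each of the others equals $2mk+O(N^2)$ for an integer $m$ with $1\le|m|\le CN$, so its modulus lies between $1$ and $k^2$. Moreover, for large $N$,
$$|k|^{4N}\le e^{\eta|k|}\qquad\text{whenever }|k|>K.\tag{2.3}$$

**Step 1: the part $v_1$.** Put
$$w=\prod_{m=-K}^K(D-m)\,v.$$
This operator kills $v_0$, and $\|v_1\|_a\le\|w\|_a$. Let $w_j^\pm$ be the components of $w$ in the levels.

Fix $j<N$. Let $P$ be the product of the $2N-1$ operators other than $\ell_j^+$, and put $f=Pw_j^+$. Then $\|w_j^+\|_a\le\|f\|_a$.

On every level other than $(j,+)$, (2.3) gives $|P|\le e^{-(b-\eta)|k|}$. On the level $(j,+)$ we have $|P|\le e^{\eta k}$ and $|e^{-t\lambda}-e^{-t\Lambda_j(k)}|\le te^{-bk}$. Therefore, for $0\le t\le T_0$,
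$$\|Pw(t)-e^{-t\Lambda_j(D)}f\|\le C\|w\|_{b-\eta}\le Ce^{-\eta K}\|w\|_a.\tag{2.4}$$

Substitute $s=(n+2j)t$ in (H2). This maps $G$ to a set at distance at least $c/N$ from the complement of $U$, hence into $U_{1/K}$. The operators $e^{-sD}$ and $e^{-t\Lambda_j(D)}$ differ by a scalar factor $e^{O(N^2)}$. So (H2), (2.4) and Lemma 5 give
$$\|w_j^+\|_a\le e^{CN^2}\Big(K^{CK}\operatorname{Obs}(v)+e^{-\eta K}\|w\|_a\Big).$$
By conjugation the same bound holds for $w_j^-$.

Sum over the $2N$ levels. Since $2Ne^{CN^2-\eta N^3}\le\frac12$ for large $N$, the last term is absorbed, and
$$\|v_1\|_a\le K^{CK}\operatorname{Obs}(v).\tag{2.5}$$

**Step 2: the part $v_0$.** We observe each mode early enough that it has decayed by a factor of at most $e^{CK}$. For $0\le J<N$ put
$$Q_J=\prod_{j<J}\ell_j^+\ell_j^-,\qquad I_J=\Big(\frac{a+2\eta}{n+2J},\frac{a+3\eta}{n+2J}\Big),\qquad t_J=\frac b{n+2J}.$$

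Let $t\in I_J$. On levels with $j<J$ we have $|Q_J|\le e^{-(b-\eta)|k|}\le e^{-a|k|}$. On levels with $j\ge J$ we have $|Q_J|\le e^{\eta|k|}$ and
$$t\lambda\ge(a+2\eta)|k|-CN^2\ge(a+\eta)|k|.$$
Thus $\|Q_Jv_1(t)\|\le\|v_1\|_a$ on $I_J$.

Fix a nonempty open set $\omega_0\Subset\omega$. For large $N$, $I_J\times\omega_0\subset U_{1/K}$. Lemma 5 and (2.5) yield
$$\|Q_Jv_0(\cdot)\|_{L^2(I_J\times\omega_0)}\le K^{CK}\operatorname{Obs}(v).$$
The modes of $v_0$ satisfy $\lambda+k^2\le2K^2$, so (2.2) applies with constant $Ce^{CK}$. Since $|I_J|\ge c/N$ and the norm of a solution is nonincreasing,
$$\|Q_Jv_0(t_J)\|\le K^{CK}\operatorname{Obs}(v).\tag{2.6}$$

Let $v_{0,0}$ be the part of $v_0$ with $\lambda<(n+2)K$. For $1\le J<N$, let $v_{0,J}$ be the part with
$$(n+2J)K\le\lambda<(n+2J+2)K.$$
These parts sum to $v_0$. On the modes of $v_{0,J}$, every factor of $Q_J$ is at least $2K-CN^2\ge1$, and $t_J\lambda\le3bK$. By orthogonality,
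$$\|v_{0,J}\|\le e^{3bK}\|Q_Jv_0(t_J)\|.$$
Sum over $J$ and use (2.5) and (2.6). ∎

### 2.3. Proof of Theorem 4

Let $T>T_0$ and $u\in\mathcal E$. Put $\mathcal O=\|u(\cdot)\|_{L^2((0,T)\times\omega)}$, and let $C_N=K^{CK}\ge1$ be the constant of Proposition 6.

Let $u^\perp$ be the part of $u$ orthogonal to $\mathcal F_N$, and put $\delta=N^{-1/2}$. For large $N$, the modes of $u^\perp$ satisfy
$$\delta\lambda\ge N^{1/2}\max(|k|,K)\ge a|k|+\tfrac12N^{7/2}.$$
Hence $\|u^\perp(t+\delta)\|\le e^{-N^{7/2}/2}\|u(t)\|_a$.

Suppose $t\ge0$ and $t+\delta+T_0\le T$. The function $v=(u-u^\perp)(t+\delta)$ lies in $\mathcal F_N$, and $\operatorname{Obs}(v)\le\mathcal O+\sqrt{T_0}\,\|u^\perp(t+\delta)\|$. Proposition 6 gives
$$\frac{\|u(t+\delta)\|_a}{C_N}\le\mathcal O+(1+\sqrt{T_0})e^{-N^{7/2}/2}\|u(t)\|_a\le\mathcal O+\frac12\,\frac{\|u(t)\|_a}{C_{2N}}.\tag{2.7}$$
The last inequality holds for large $N$, because $\log C_{2N}=O(N^3\log N)$.

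Put $N_m=2^mN_0$ and $s_m=\sum_{i\ge m}N_i^{-1/2}$. Choose $N_0$, independently of $u$, so large that (2.7) holds for all $N\ge N_0$ and $s_0\le T-T_0$. The numbers $x_m=\|u(s_m)\|_a/C_{N_m}$ are bounded by $\|u\|$ and satisfy $x_m\le\mathcal O+\frac12x_{m+1}$. Hence $x_0\le2\mathcal O$.

Finally $n(T-s_0)\ge b>a$, so (2.1) gives
$$\|u(T)\|\le\|u(s_0)\|_a\le2C_{N_0}\mathcal O.\qquad∎$$

## 3. Proof of Theorem 1

### 3.1. The ladder

In all four models, $\mathcal L=\sum(W_\alpha^*W_\alpha+W_\alpha W_\alpha^*)$ is a real sum of squares, $\mathcal L+D^2$ is elliptic, and
$$\mathcal L=2\sum_\alpha W_\alpha^*W_\alpha+nD,\qquad DW_\alpha=W_\alpha(D+2\kappa),\qquad\mathcal LW_\alpha=W_\alpha(\mathcal L-2D-2\kappa).\tag{3.1}$$
In models 2–4 this follows directly from the bracket relations.

For model 1, decompose into harmonic polynomials of bidegree $(p,q)$ [F]. On these, $D=p-q$, $\mathcal L=2pq+n(p+q)$ and $\sum W_\alpha^*W_\alpha=q(p+n)$. Each $W_\alpha$ changes the bidegree to $(p+1,q-1)$. This gives (3.1).

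The first identity in (3.1), together with conjugation, gives (2.1). It also shows that $\mathcal L=nD$ on $\mathcal A$, so the frequencies in $\mathcal A$ are nonnegative.

For a word $I=(\alpha_1,\dots,\alpha_i)$ put $W_I=W_{\alpha_1}\cdots W_{\alpha_i}$. If $f$ has eigenvalues $(\lambda,k)$, then $W_If$ vanishes or has eigenvalues
$$(\lambda-2ik-2\kappa i^2,\ k+2\kappa i).\tag{3.2}$$
By (3.1), $2\sum_\alpha\|W_\alpha W_If\|^2=(\lambda-\Lambda_i(k))\|W_If\|^2$. Therefore
$$\sum_{|I|=j}\|W_If\|^2=\|f\|^2\prod_{i<j}\frac{\lambda-\Lambda_i(k)}2.\tag{3.3}$$

Let $k>K$ and $\lambda\le Nk$. For large $N$ we have $\Lambda_{i+1}(k)-\Lambda_i(k)\ge k$ for $i\le N$. So there is a least $j<N$ with $\Lambda_j(k)\ge\lambda$. Nonnegativity of (3.3) for words of length $j+1$ forces $\lambda=\Lambda_j(k)$. This proves (H1).

The same argument, with $j\le N$, applies to every $\lambda\le\Lambda_N(k)$. Thus $\mathcal L=\Lambda_j(k)$ exactly on $H_{j,k}$, for $j<N$ and $k>K$.

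**Lemma 7.** *Let $a>0$, let $G_0\subset\mathbb R\times M$ be compact, and let $G$ be a compact neighbourhood of $G_0$. Suppose that, for large $N$,*
$$\|g\|_a\le C\sup_{G_0}|e^{-sD}g|\quad\text{for all }g\in\mathcal A\text{ with frequencies}>K/2.\tag{3.4}$$
*Then, for large $N$ and $j<N$, every finite sum $f$ of joint eigenfunctions with $k>K$ and $\lambda=\Lambda_j(k)$ satisfies*
$$\|f\|_a\le(CN)^N\|e^{-sD}f\|_{L^2(G)}.$$

*Proof.* For $|I|=j$, (3.2) and (3.3) show that $W_If$ lies in $\mathcal A$ and has frequencies greater than $K/2$. Each factor in (3.3) is at least $1$, and different frequencies remain orthogonal. Hence
$$\|f\|_a^2\le e^{4|\kappa|aN}\sum_{|I|=j}\|W_If\|_a^2.\tag{3.5}$$

For $|I|=i\le j$, put $F_I=e^{-sD}W_If$. By (3.2), $\mathcal LF_I=\Lambda_{j-i}(D)F_I$. Since $\partial_s^2F_I=D^2F_I$,
$$(-\partial_s^2+D^2+\mathcal L)F_I=\Lambda_{j-i}(D)F_I.\tag{3.6}$$
The operator on the left is a fixed elliptic operator on $\mathbb R\times M$. The operator on the right has first-order coefficient $O(N)$ and zeroth-order coefficient $O(N^2)$.

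Consider two nested neighbourhoods of $G_0$ whose radii differ by $c/N$. Caccioppoli's inequality bounds the $L^2$ norm of $\nabla F_I$ on the smaller by $CN$ times the $L^2$ norm of $F_I$ on the larger. Also $F_{(\alpha,I)}=e^{-2\kappa s}W_\alpha F_I$. After $j$ steps we obtain
$$\|F_I\|_{L^2(G_1)}\le(CN)^N\|e^{-sD}f\|_{L^2(G)},\qquad|I|=j,$$
on a fixed neighbourhood $G_1$ of $G_0$.

For $|I|=j$, equation (3.6) does not depend on $N$ or $j$. Interior elliptic regularity gives $\sup_{G_0}|F_I|\le C\|F_I\|_{L^2(G_1)}$. Combine this with (3.4) and (3.5), noting that there are at most $C^N$ words. ∎

### 3.2. The upper bound

Let $E\subset\omega$ be compact with $\Theta(E)<\infty$. Take $S>\Theta(E)$ and $\varepsilon>0$, and set
$$a=S+\varepsilon,\qquad b=S+4\varepsilon,\qquad G_0=[\varepsilon,S+3\varepsilon]\times E.\tag{3.7}$$
Let $G\subset(0,b)\times\omega$ be a compact neighbourhood of $G_0$.

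On $\mathcal A$ the elliptic operator $\mathcal L+D^2$ equals $nD+D^2$. Sobolev embedding therefore gives $\sup_M|e^{-sD}g|\le C\|g\|_{s-\varepsilon}$ for $g\in\mathcal A$ and $s\ge\varepsilon$. Applying (1.2) to $e^{-\varepsilon D}g$, we get
$$\|g\|_a\le C\sup_{s\ge\varepsilon}\sup_E|e^{-sD}g|\le C\sup_{G_0}|e^{-sD}g|+C\|g\|_{a+\varepsilon}.$$
If the frequencies of $g$ exceed $K/2$, the last term is at most $Ce^{-\varepsilon K/2}\|g\|_a$ and can be absorbed. This proves (3.4).

Lemma 7 now gives (H2), and Theorem 4 gives $nT^*(\omega)\le S+4\varepsilon$. Let $S\downarrow\Theta(E)$ and $\varepsilon\downarrow0$.

### 3.3. The lower bound and equality

Suppose that (1.1) holds at time $T$, and let $g\in\mathcal A$. Since $e^{-sD}$ is multiplicative on $\mathcal A$, we have $e^{-t\mathcal L}(g^m)=(e^{-ntD}g)^m$. Thus
$$\|(e^{-nTD}g)^m\|\le C\Big(\sup_{s\ge0}\sup_{\overline\omega}|e^{-sD}g|\Big)^m.$$
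Take $m$-th roots and let $m\to\infty$. This gives $\Theta(\overline\omega)\le nT$.

The function $c\mapsto\Theta(\{\varphi\le c\})\in[0,\infty]$ is nonincreasing, so it is continuous outside a countable set. At a point of continuity, $\omega=\{\varphi<c\}$ satisfies
$$\inf_{E\subset\omega}\Theta(E)=\lim_{c'\uparrow c}\Theta(\{\varphi\le c'\})=\Theta(\{\varphi\le c\})\le\Theta(\overline\omega).$$
So the two bounds coincide. ∎

## 4. Proof of Theorem 3

We use Section 2 with $M=\overline{B_R}\times\mathbb T$, $D=-i\partial_y$ and $\kappa=0$. At frequency $k$, $\mathcal L$ is the Dirichlet oscillator $-\Delta_x+k^2|x|^2$. Comparison with the oscillator on $\mathbb R^n$ gives (2.1). Functions on $M$ are extended by zero to $\mathbb R^n\times\mathbb T$.

### 4.1. Comparison with Hermite functions

For $k>0$, let $\mathcal H_{j,k}$ be the joint eigenspace on $\mathbb R^n\times\mathbb T$ with eigenvalues $((n+2j)k,k)$. It is spanned by rescaled Hermite functions of degree $j$, multiplied by $e^{iky}$.

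**Lemma 8.** *Fix $0<b<R^2/2$. Then (H1) holds. Moreover, for large $k$ and $j\le k^{1/3}$, there is a linear bijection $\Pi:\mathcal H_{j,k}\to H_{j,k}$ with*
$$\|\Pi h-h\|_{L^2(\mathbb R^n\times\mathbb T)}\le e^{-bk}\|h\|_{L^2(\mathbb R^n\times\mathbb T)}.$$

*Proof.* Choose $r<R$ and $\sigma$ with $b<\sigma<r^2/2$. Take $\chi\in C_c^\infty(B_R)$ equal to $1$ on $B_r$, and put $J=\lfloor k^{1/3}\rfloor$.

There are at most $(J+1)^n$ normalised rescaled Hermite functions of degree at most $J$. They and their gradients are bounded by $(Ck(1+|x|))^{CJ}e^{-k|x|^2/2}$. Since $J\log k=o(k)$, every $h\in\sum_{j\le J}\mathcal H_{j,k}$ satisfies, for large $k$,
$$\int_{|x|>r}\big(|\nabla_xh|^2+(1+k^2|x|^2)|h|^2\big)\le e^{-2\sigma k}\|h\|^2.\tag{4.1}$$
So the Rayleigh quotients of $h$ and $\chi h$ differ by at most $e^{-bk}$.

Apply the min–max principle. Each Dirichlet eigenvalue is at least the corresponding eigenvalue on $\mathbb R^n$. The first $\sum_{j\le J}\dim\mathcal H_{j,k}$ of them exceed it by at most $e^{-bk}$, and the others are at least $(n+2J+2)k$. This proves (H1). It also shows that $\dim H_{j,k}=\dim\mathcal H_{j,k}$, and that the rest of the spectrum at frequency $k$ lies at distance at least $k$ from $(n+2j)k$.

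For $h\in\mathcal H_{j,k}$, let $\Pi h$ be the orthogonal projection of $\chi h$ onto $H_{j,k}$. By (4.1),
$$\|(\mathcal L-(n+2j)k)(\chi h)\|\le Ce^{-\sigma k}\|h\|.$$
The spectral gap and (4.1) give $\|\Pi h-h\|\le Ce^{-\sigma k}\|h\|$. In particular $\Pi$ is injective, hence bijective. ∎

### 4.2. The upper bound

Assume $d(\omega)<\infty$. The function $y\mapsto\inf\{|x|:(x,y)\in\omega\}$ is upper semicontinuous with values less than $R$, so $d(\omega)<R$.

Choose $S>d(\omega)^2/2$ and $\varepsilon>0$ with $S+4\varepsilon<R^2/2$. By compactness of $\mathbb T$, some compact set $E\subset\omega\cap\{|x|^2/2<S\}$ meets every slice $\{y=\text{const}\}$. Define $a,b,G_0,G$ as in §3.2.

On $\mathbb R^n\times\mathbb T$, the fields $W_\alpha=(\partial_{x_\alpha}+x_\alpha D)/\sqrt2$ satisfy (3.1) with $\kappa=0$. The proof of Lemma 7 uses only these identities and local elliptic estimates, so it applies to sums of Hermite functions. The role of $\mathcal A$ is played by the functions
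$$g=p(\zeta),\qquad\zeta=e^{-|x|^2/2+iy},$$
where $p(z)=\sum_{k\ge1}c_kz^k$ is a polynomial. For these,
$$\|g\|_a^2=2\pi\sum_k(\pi/k)^{n/2}|c_k|^2e^{-2ak}\le C\max_{|z|=e^{-a}}|p(z)|^2.$$
Every point of the circle $|z|=e^{-a}$ equals $e^{-s}\zeta(x,y)$ for some $(x,y)\in E$, with $s=a-|x|^2/2\in[\varepsilon,S+\varepsilon]$. Hence (3.4) holds.

Let $j<N$, and let $f\in\sum_{k>K}H_{j,k}$ be a finite sum. Define $h$ by applying $\Pi^{-1}$ at each frequency. By Lemma 8 and orthogonality in $y$,
$$\|e^{-sD}(f-h)\|\le2\|f\|_b\le2e^{-\varepsilon K}\|f\|_a,\qquad s\ge0.$$
Applying Lemma 7 to $h$, we obtain
$$\|f\|_a\le(CN)^N\Big(\|e^{-sD}f\|_{L^2(G)}+e^{-\varepsilon K}\|f\|_a\Big).$$
The last term is absorbed for large $N$, which proves (H2). Theorem 4 gives $nT^*(\omega)\le S+4\varepsilon$, and the upper bound follows.

On $B_R\times(0,\pi)$, extend solutions oddly in $y$. The union of $\omega$ and its reflection is open in $B_R\times\mathbb T$ and has the same value of $d$, so the bound just proved applies.

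### 4.3. The lower bound

Let $0<nT<b<\min(d(\overline\omega),R)^2/2$. Choose $y_0$ such that $|x|^2/2>b$ whenever $(x,y_0)\in\overline\omega$. The set
$$Z=\{|z|\le e^{-b}\}\cup\{r\zeta(x,y):0\le r\le1,\ (x,y)\in\overline\omega\}$$
is compact and star-shaped, and it omits $z_0=e^{-nT+iy_0}$. Runge's theorem gives a polynomial $p$ with $p(0)=0$, $|p|\le1$ on $Z$, and $|p(z_0)|>1$.

Put $f_k=\Pi(\zeta^k)$ for large $k$, and $f_k=0$ for the finitely many other $k\ge1$. Lemma 8 gives
$$\|f_k(t)-e^{-nkt}\zeta^k\|_{L^2(M)}\le Ce^{-bk},\qquad0\le t\le T.$$
Write $p^m=\sum c_kz^k$ and $u_m=\sum c_kf_k$. By orthogonality in $y$ and Parseval's identity on the circle $|z|=e^{-b}$,
$$\|u_m(t)-p(e^{-nt}\zeta)^m\|_{L^2(M)}^2\le C\sum_k|c_k|^2e^{-2bk}\le C.$$
So $u_m(\cdot)$ stays bounded in $L^2((0,T)\times\omega)$. But $|p(e^{-nT}\zeta)|>1$ near $(0,y_0)$, so $\|u_m(T)\|\to\infty$. Thus (1.1) fails. ∎

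## 5. Proof of Corollary 2

**(a)** Let $E_c=S^{2n+1}\cap\{\operatorname{Re}z_1\le c\}$ with $0\le c<1$. The compact set $\{|z|\le1,\ \operatorname{Re}z_1\le c\}$ contains the cone over $E_c$. It is convex, hence polynomially convex. By the maximum principle on the slices $z_1=\text{const}$, it also lies in the hull of $E_c$. It is therefore the hull of the cone, and $e^{-\Theta(E_c)}=c$.

Theorem 1 gives the result for $c\ge0$. The case $c<0$ follows by monotonicity.

**(b)** The elements $g_k\in\mathcal A$ of frequency $k$ are the holomorphic sections of the $k$-th power of a Hermitian line bundle on $\Sigma$. Applying the first identity of (3.1) to a local branch of $\log g_k$ gives $\Delta\log|g_k|=-k$ away from the zeros. So the bundle is positive.

Let $F$ be the closure of a nonempty, smoothly bounded open set. Let $\tau_F$ solve $-\Delta\tau_F=1$ off $F$ and vanish on $F$. By the maximum principle, $\tau_F$ is the largest upper semicontinuous quasi-subharmonic function $\psi$ with $\Delta\psi\ge-1$ on $\Sigma$ and $\psi\le0$ on $F$. The Siciak–Zaharjuta theorem for positive line bundles [GZ] states that this extremal function equals
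$$\sup\Big\{\tfrac1k\log|g_k|:\ k\ge1,\ \sup_F|g_k|\le1\Big\}.$$
Testing (1.2) on the $g_k$ gives $\Theta(\pi^{-1}F)\ge\max\tau_F$.

Conversely, let $g=\sum g_k\in\mathcal A$ satisfy $|g|\le1$ on $\pi^{-1}F$. Its Fourier components obey the same bound there, so $|g_k|\le e^{k\max\tau_F}$ on $M$. For $S>\max\tau_F$, summing gives $\sup_M|e^{-SD}g|\le C_S$. Applying this to the powers of $g$ removes the constant. Hence $\Theta(\pi^{-1}F)=\max\tau_F$.

Finally, $\max\tau_F\to\max\tau$ as $F$ increases to $\Omega$ through its inner parallel sets, by continuity of the Dirichlet problem under smooth deformations of the domain. So the two bounds of Theorem 1 coincide. ∎
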